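\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.4em}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\tX}{\widetilde X}
\newcommand{\db}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}
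\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title[$L^2$ holomorphic forms and Koll\'ar's conjecture]{Vanishing of $L^2$ holomorphic forms and Koll\'ar's conjecture on the Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Koll\'ar conjectured that $\chi(X,K_X)\geq 0$ for every smooth complex projective variety $X$ with generically large fundamental group. Deng and Wang proved this when $\pi_1(X)$ has a generically large complex linear representation. We prove the conjecture without any linearity assumption, and for all compact K\"ahler manifolds. It follows from a vanishing theorem: a Galois cover with no positive-dimensional compact subvariety through a very general point carries no nonzero $L^2$ holomorphic form of degree less than its dimension. The main step uses almost plurisubharmonic partitions of unity to construct a decomposable holomorphic form with unitary coefficients.
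\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main theorem}
This paper settles the following problem from \cite[Conjecture 18.12.1]{Kol95}.

\begin{conj}[Koll\'ar]\label{conj}
A smooth complex projective variety $X$ with generically large fundamental group satisfies $\chi(X,K_X)\geq0$.
\end{conj}

Let $X$ be a compact K\"ahler $n$-fold and let $\tX\to X$ be a connected Galois cover with group $\Gamma$. Let $c$ be the least integer such that all compact irreducible analytic subsets of $\tX$ of dimension $>c$ lie over some countable union of proper analytic subsets of $X$. Put
\[
\sd(X,\Gamma):=n-c .
\]
This is the dimension of the Shafarevich variety of Campana and Koll\'ar \cite{Cam94,Kol95}. We call $\Gamma$ \emph{generically large} if $\sd(X,\Gamma)=n$. Equivalently, $\pi_1(Z^{\rm norm})$ has infinite image in $\Gamma$ for every positive-dimensional irreducible subvariety $Z$ through a very general point. We write $H^{p,q}_{(2)}(\tX)$ for reduced $L^2$-Dolbeault cohomology and $\dim_\Gamma$ for von Neumann dimension.

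\begin{thmx}\label{thmA}
Let $X$ be a compact K\"ahler $n$-fold, and let $\tX\to X$ be a Galois cover whose group $\Gamma$ is generically large.
\begin{enumerate}
\item $H^{p,0}_{(2)}(\tX)=0$ for $p<n$, and $H^{n,q}_{(2)}(\tX)=0$ for $q>0$.
\item $\chi(X,K_X)=\dim_\Gamma H^{n,0}_{(2)}(\tX)\geq0$.
\item If $\chi(X,K_X)>0$, then $X$ is a projective variety of general type.
\end{enumerate}
\end{thmx}

Conjecture \ref{conj} is (ii) for the universal cover. We deduce Theorem \ref{thmA} from a statement about arbitrary Galois covers.

\begin{thmx}\label{thmB}
Let $X$ be a smooth projective variety, $\tX\to X$ a Galois cover with group $\Gamma$, and $L$ a unitary flat line bundle on $X$. If $p<\sd(X,\Gamma)$, then every $L^2$ holomorphic $p$-form on $\tX$ with values in $L$ is zero.
\end{thmx}

The range of $p$ is optimal, as one sees on the product of a projective space with curves of genus at least two. The plan of the proof is given at the start of Section \ref{sec:first}.

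\subsection{Earlier results and sources of the method}
Green and Lazarsfeld \cite{GL87} proved Conjecture \ref{conj} for varieties of maximal Albanese dimension. Gromov treated $L^2$ holomorphic $1$-forms in \cite{Gro89} and K\"ahler hyperbolic manifolds in \cite{Gro91}. Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ} extended the latter argument to primitives of linear growth.

The closest result is that of Deng and Wang \cite{DW}. They prove the conclusions of Theorem \ref{thmA} for the universal cover of a projective manifold admitting a generically large representation $\pi_1(X)\to\GL_N(\C)$; see also the survey \cite{Den}. They use the constructions behind the linear Shafarevich theorem \cite{Eys04,EKPR}. That route is not available in general: according to the preprint \cite{OAIb}, a projective manifold with large fundamental group can have a non-Stein universal cover.

We owe several ideas to earlier work. Lemma \ref{lem:psh} is a version of the integration by parts in \cite{CX,JZ,DW}, and the use of harmonic maps in Section \ref{sec:linear} follows \cite{JZ,DW}. Proposition \ref{prop:GL} adapts the deformation argument of \cite{GL87} to von Neumann dimension. Section \ref{sec:unitary} follows Mok's study of foliations defined by forms with Hilbert space coefficients \cite{Mok00}. A similar minimal rank argument for maps to Hilbert projective space appears in OpenAI's preprint on the abelianity conjecture \cite{OAIa}.

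The same preprint shows that, on any infinite Galois cover of a compact K\"ahler manifold, zero is in the spectrum of the Laplacian on $(q,0)$-forms for some $q$. Its strategy of negative potentials, weighted solutions and repeated localization inspired Section \ref{sec:core}. We need more than existence, namely a \emph{decomposable} form whose factors divide all the given $L^2$ forms. We obtain it from a partition of unity adapted to the growth of $\Gamma$ and from the associated Whitney forms. No result of \cite{DW,OAIa,OAIb} is used in the proofs.

\subsection{Notation and conventions}
\begin{itemize}[leftmargin=1.5em]
\item $\omega$ is a K\"ahler form on $X$, lifted to $\tX$ without change of name, and $dd^c=i\partial\db$. Plurisubharmonic is abbreviated to psh.
\item $\cH^p(L)$ is the space of $L^2$ holomorphic $p$-forms on $\tX$ with values in the unitary flat line bundle $L$.
\item A $(1,0)$-form $\xi$ \emph{kills} a form $\alpha$ if $\xi\wedge\alpha=0$. At a point, the covectors killing a nonzero $(q,0)$-form span a space of dimension at most $q$. If the dimension is $q$, the form is the wedge product of a basis.
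\item For a $(q,0)$-form $\beta$, we let $S_\beta$ be the positive $(n-1,n-1)$-form with $i\xi\wedge\bar\xi\wedge S_\beta=|\xi\wedge\beta|^2dV$. For $q<n$ it is a constant multiple of $\beta\wedge\bar\beta\wedge\omega^{n-q-1}$.
\item $\|w\|_\psi^2=\int|w|^2e^\psi dV$, and $\partial_\psi^*$ is the adjoint of $\partial$ for this norm. The $L^2$ norm on a subset $Y$ is $\|w\|_{L^2(Y)}$.
\item An \emph{infinite linear representation} is a homomorphism $\Gamma\to\GL_N(\C)$ with infinite image. If $\Gamma$ has none, then neither has any subgroup of finite index.
\end{itemize}

\section{First integrals of $L^2$ holomorphic forms}\label{sec:first}

We prove Theorem \ref{thmB} by induction on $p$. The induction step needs a nonconstant rational function whose differential kills a nonzero $L^2$ form. Section \ref{sec:linear} finds one when $\Gamma$ has an infinite linear representation. Otherwise, Section \ref{sec:unitary} finds one from a suitable Hilbert space of holomorphic forms, which we call a transverse system. For amenable $\Gamma$ such a system comes from a harmonic map. For non-amenable $\Gamma$ it is constructed in Section \ref{sec:core}.

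Let $\psi$ be a smooth real function on $\tX$ which is bounded together with its derivatives. Let $w$ be an $L$-valued $(q,0)$-form in $W^{1,2}$. The Bochner--Kodaira identity \cite[Chapter VII]{Dem}, applied to $e^\psi w$ and the metric $e^{-\psi}$, reads
\begin{equation}\label{BK}
\|\partial w\|_\psi^2+\|\partial_\psi^*w\|_\psi^2=\|\db(e^\psi w)\|^2_{-\psi}+\int_{\tX} e^\psi\,dd^c\psi\wedge S_w .
\end{equation}
For $\psi=0$ it shows that the elements of $\cH^p(L)$ are harmonic and closed. In particular $\cH^0(L)=0$ when $\Gamma$ is infinite. The mean value inequality gives
\begin{equation}\label{mean}
\sum_{\gamma\in\Gamma}\sup_{\gamma K}|\alpha|^2\leq C_K\|\alpha\|^2\qquad(\alpha\in\cH^p(L),\ K\subset\tX\text{ compact}).
\end{equation}
For a morphism $X'\to X$ of compact K\"ahler manifolds, we always equip $X'$ with a connected component $\tX'$ of $X'\times_X\tX$, and denote its group by $\Gamma'$. By \eqref{mean}, $L^2$ holomorphic forms on $\tX$ pull back to $L^2$ forms on $\tX'$.

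\begin{lemma}\label{lem:psh}
If $u$ is a Lipschitz psh function on $\tX$, then $\partial u$ kills $\cH^p(L)$ almost everywhere, for all $p$ and $L$.
\end{lemma}

\begin{proof}
Replacing $u$ by $\max(u+a,0)$ for arbitrary $a$, we may assume $u\geq0$. Then $dd^cu^2\geq2i\partial u\wedge\db u$. For $\alpha\in\cH^p(L)$ the form $S_\alpha$ is closed. Integration by parts and Cauchy--Schwarz therefore give
\[
\int\zeta^2|\partial u\wedge\alpha|^2\leq C\int u^2|d\zeta|^2|\alpha|^2
\]
for compactly supported $\zeta$. Take $\zeta=1$ on the ball of radius $r$, supported in the ball of radius $2r$, with $|d\zeta|\leq C/r$. Then $u|d\zeta|$ is bounded independently of $r$, so the right side tends to zero.
\end{proof}

\begin{definition}
Let $X$ be projective. We say that $(X,\Gamma)$ \emph{has a first integral in degree $p$} if there are a generically finite surjective morphism $X'\to X$ from a smooth projective variety, a unitary flat line bundle $L'$ on $X'$, a nonzero $\alpha\in\cH^p(L')$ on $\tX'$, and a nonconstant rational function $\varphi$ on $X'$ with $d\varphi\wedge\alpha=0$.
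\end{definition}

\begin{lemma}\label{lem:descent}
Suppose that $p\geq1$ and that $(X,\Gamma)$ has a first integral in degree $p$. Then there are a smooth projective variety $Y$ and a Galois cover of $Y$, with group $\Gamma_Y$, such that $\sd(Y,\Gamma_Y)\geq\sd(X,\Gamma)-1$ and $\cH^{p-1}(L_Y)\neq0$ for some $L_Y$.
\end{lemma}

\begin{proof}
After blowing up, $\varphi$ is a morphism to $\bP^1$. Let $Y$ be a component of a very general fibre. Along the preimage of $Y$ in $\tX'$ we have $\alpha=d\varphi\wedge\alpha_Y$ for a unique holomorphic $(p-1)$-form $\alpha_Y$ on that preimage. It is nonzero on some component, and it is $L^2$ by \eqref{mean}. The map $Y\to X$ is generically finite onto an image passing through a very general point. Hence the integer $c$ in the definition of $\sd$ does not increase.
\end{proof}

The same remark shows that $\sd(X',\Gamma')\geq\sd(X,\Gamma)$ for generically finite surjective $X'\to X$. Rational functions will be produced by the following standard argument.

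\begin{lemma}\label{lem:leaves}
Let $\mathcal G$ be a singular holomorphic foliation of codimension $k\geq1$ on a projective manifold $X$, regular on a Zariski open set $X^0$. Let $\theta$ be a smooth closed semipositive $(1,1)$-form on $X^0$ with kernel $\mathcal G$ and with $\int_{X^0}\theta^k\wedge\omega^{n-k}<\infty$. Assume that some transversal $k$-disc $T\subset X^0$ meets each leaf in finitely many points. Then some nonconstant rational function is constant on the leaves.
\end{lemma}

\begin{proof}
The form $\theta^k$ is a holonomy invariant transverse measure. Let $F_t$ be the leaf through $t\in T$. Up to a constant, the integral of $\theta^k\wedge\omega^{n-k}$ over the saturation of $T$ is
\[
\int_T\frac{\vol(F_t)}{\#(F_t\cap T)}\,\theta^k .
\]
So almost every $F_t$ has finite volume. Such a leaf has finitely many plaques in each relatively compact flow box, and is thus closed and analytic in $X^0$. Its closure in $X$ is algebraic by Bishop's theorem \cite{Bis}. The subvarieties tangent to $\mathcal G$ form countably many algebraic families, so one family of leaf closures dominates $X$. The resulting rational map to the Chow variety gives the function.
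\end{proof}

\section{Constructing first integrals from linear representations}\label{sec:linear}

In Sections \ref{sec:linear}--\ref{sec:core}, $X$ is projective.

\subsection{Deforming the flat line bundle}

\begin{proposition}\label{prop:GL}
Assume that $\cH^{p-1}(L)=0$ for all $L$, and that $\cH^p(L)\neq0$ for some $L$. If a nonzero $\eta\in H^0(X,\Omega^1_X)$ kills $\cH^p(L)$ for all $L$, then $(X,\Gamma)$ has a first integral in degree $p$.
\end{proposition}

\begin{proof}
For $\xi\in H^0(X,\Omega_X^1)$, let $L_\xi$ be $L$ with $\bar\xi-\xi$ added to its connection. Its operators are $\db+\bar\xi\wedge$ and $\partial-\xi\wedge$. Let $N_q(L;\lambda)$ be the $\Gamma$-dimension of the spectral subspace of $\db^*\db$ on $(q,0)$-forms for the interval $[0,\lambda^2]$. It is finite and right continuous in $\lambda$. The min-max principle gives
\begin{equation}\label{minmax}
N_q(L_\xi;\lambda)\leq N_q(L;\lambda+C|\xi|).
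\end{equation}
So $h(L):=\dim_\Gamma\cH^p(L)$ is upper semicontinuous on the compact group of unitary flat line bundles. Let $Z$ be the compact set on which $h$ attains its maximum, which is positive.

\smallskip\noindent\textbf{Step 1.} \emph{The function $t\mapsto h(L_{t\xi})$ is almost everywhere constant on $\C$.}

We work near an arbitrary point, which we may take to be $t=0$. Write $z=\bar t$ and $\db+z\bar\xi\wedge=A+zB$ on $(p,0)$-forms. Let $\Pi$ be the spectral projection of $A^*A$ for $[0,1]$, and put $G=(A^*A)^{-1}(1-\Pi)A^*$. Then $GA=1-\Pi$, and both $G$ and $AG$ are bounded. If $(A+zB)u=0$, then $(1+zGB)u=\Pi u$. For small $z$, the kernel of $A+zB$ is therefore isomorphic to that of the bounded holomorphic family
\[
R_z=(A+zB)(1+zGB)^{-1}\big|_{\operatorname{im}\Pi}.
\]
Since $\Pi$ has finite trace, $\tr_\Gamma\log(\ep+R_z^*R_z)$ is defined. It is subharmonic in $z$. Indeed, for $F=(\sqrt\ep,R_z)$ its $\partial_z\partial_{\bar z}$-derivative is $\tr_\Gamma\big((F^*F)^{-1}F'^*(1-\Pi_F)F'\big)\geq0$, where $\Pi_F$ is the projection on the image of $F$. After division by $|\log\ep|$, it converges boundedly to $-h(L_{t\xi})$ as $\ep\to0$. Thus $-h(L_{t\xi})$ is a bounded subharmonic distribution on $\C$, hence constant.

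\smallskip\noindent\textbf{Step 2.} \emph{If $L\in Z$ and $\xi$ kills $\cH^p(L)$, then $L_{t\xi}\in Z$ for all $t\in\C$.}

Let $V_t$ be the space of $\alpha\in\cH^p(L)$ orthogonal to $\cH^p(L_{t\xi})$. Then $\dim_\Gamma V_t\geq h(L)-h(L_{t\xi})$. Each $\alpha\in V_t$ is closed for $\partial_t=\partial-t\xi\wedge$, so it lies in the closure of the image of $\partial_t$. It also satisfies $\|\partial_t^*\alpha\|\leq C|t|\|\alpha\|$. The polar decomposition of $\partial_t$ carries $V_t$ isometrically to a space of $\partial_t^*$-closed $(p-1,0)$-forms on which $\partial_t$ has norm at most $C|t|$. By \eqref{BK} and \eqref{minmax},
\[
\dim_\Gamma V_t\leq N_{p-1}(L;C'|t|)\longrightarrow\dim_\Gamma\cH^{p-1}(L)=0\qquad(t\to0).
\]
So the constant in Step 1 is $h(L)$. Upper semicontinuity proves the claim.

\smallskip\noindent\textbf{Step 3.} \emph{If $L_{t\xi}\in Z$ for all real $t$, then $\xi$ kills $\cH^p(L)$.}

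Let $\Pi_t$ be the projection on $\cH^p(L_{t\xi})$, and let $E_\lambda$ be the spectral projection defining $N_p(L;\lambda)$. We have
\[
\tr_\Gamma\Pi_t(1-E_\lambda)\leq Ct^2\lambda^{-2},\qquad \tr_\Gamma\Pi_t(E_\lambda-\Pi_0)\leq N_p(L;\lambda)-h(L).
\]
All the $\Pi_t$ have trace $h(L)$, so $\tr_\Gamma(\Pi_t-\Pi_0)^2\to0$ as $t\to0$. For $t\neq0$ and $\alpha\in\cH^p(L_{t\xi})$, the form $\xi\wedge\alpha=t^{-1}\partial\alpha$ is orthogonal to $\cH^{p+1}(L)$. In the limit, $\xi\wedge\cH^p(L)$ is orthogonal to $\cH^{p+1}(L)$. It is also contained in $\cH^{p+1}(L)$, so it is zero.

\smallskip\noindent\textbf{Step 4.} Let $H$ be the complex vector space of holomorphic $1$-forms killing $\cH^p(L)$ for all $L\in Z$. It contains $\eta$. By Step 2, $Z$ is invariant under the subgroup $\{\mathcal O_\xi:\xi\in H\}$ of $\operatorname{Pic}^0(X)$, hence under its closure. By Step 3, the Lie algebra of that closure is again $H$. So the subgroup is an abelian subvariety. Dually, $H$ is the pull-back of the space of $1$-forms under a nonconstant morphism from $X$ to an abelian variety. Take for $\varphi$ the pull-back of a general rational function.
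\end{proof}

\subsection{Harmonic maps}

\begin{proposition}\label{prop:linear}
Assume that $\cH^p(L)\neq0$ for some $L$, and that $\cH^{p-1}(L')=0$ on $\tX'$ for all generically finite surjective $X'\to X$ and all $L'$. If $\Gamma$ has an infinite linear representation, then $(X,\Gamma)$ has a first integral in degree $p$.
\end{proposition}

\begin{proof}
If a subgroup of finite index surjects onto $\Z$, then a finite \'etale cover carries a holomorphic $1$-form $\eta\neq0$ which lifts to $\partial u$, with $u$ Lipschitz and pluriharmonic on $\tX$. Lemma \ref{lem:psh} and Proposition \ref{prop:GL} then apply.

Assume that there is no such subgroup. Then an infinite linear image of $\Gamma$ cannot be virtually unipotent. Hence there is an irreducible $\varrho:\Gamma\to\GL_N(\C)$ with infinite image, and $\det\varrho$ has finite order. Let $k$ be the finitely generated field generated by its matrix entries.

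\smallskip\noindent\textbf{Case 1: some trace of $\varrho$ is not an algebraic integer.}
As in \cite[Lemma 4.1]{Tit}, we embed $k$ in a finite extension $K$ of some $\mathbb Q_\ell$ so that this trace has absolute value $>1$. Then $\Gamma$ has unbounded orbits in the building of $\mathrm{PGL}_N(K)$, and fixes no point at infinity. By \cite{GS,KS} there is a nonconstant equivariant Lipschitz map $f$ from $\tX$ to the building. Outside a closed set of Hausdorff codimension at least two, $f$ is locally a pluriharmonic map into an apartment. The spectral cover construction \cite[\S3.3]{Eys04} gives a generically finite surjective $X'\to X$ and a nonzero holomorphic $1$-form $\eta$ on $X'$ which, on some open set, is the pull-back of a component of $\partial f$.

The distance functions $d(f(\cdot),y)$ are psh where $f$ is regular, by convexity. Being Lipschitz, they are psh everywhere. Apply Lemma \ref{lem:psh} on $\tX'$ and let $y$ vary in an apartment. We find that $\eta$ kills every $\cH^p(L')$ on an open set, hence everywhere. Proposition \ref{prop:GL} applies to $X'$.

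\smallskip\noindent\textbf{Case 2: all traces are algebraic integers.}
They lie in the ring of integers $\mathfrak o$ of a number field. Choose $g_1,\dots,g_{N^2}\in\varrho(\Gamma)$ forming a basis of the matrix algebra. The map $x\mapsto(\tr xg_l)_l$ embeds the ring $\Z[\varrho(\Gamma)]$ in $\mathfrak o^{N^2}$. Left multiplication on this ring is a semisimple representation $\Gamma\to\GL_m(\Z)$ with infinite image. By \cite{Cor,Sim} there is a nonconstant equivariant pluriharmonic map $f:\tX\to\GL_m(\R)/\mathrm O(m)$. Its derivative is $\vartheta+\vartheta^*$, where $\vartheta$ is a holomorphic Higgs field on $X$. Lemma \ref{lem:psh}, applied to distance functions, shows that the entries of $\vartheta$ kill all $L^2$ holomorphic forms on every $\tX'$.

If $\vartheta$ has a nonzero eigenvalue, that eigenvalue is a holomorphic $1$-form on a spectral cover $X'$, and Proposition \ref{prop:GL} applies. Otherwise each $\vartheta(v)$ is nilpotent, so $\vartheta(v)+\vartheta(v)^*=0$ forces $\vartheta(v)=0$. Then $f$ is constant on the leaves of the foliation $\ker\vartheta$, and is injective on a small transversal at a general point. Since $\GL_m(\Z)$ acts properly, each leaf in $X$ meets a small transversal in finitely many points. Lemma \ref{lem:leaves}, with $\theta=i\tr(\vartheta\wedge\vartheta^*)$, gives a rational function $\varphi$. Its differential is a combination of entries of $\vartheta$, so it kills $\cH^p(L)$.
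\end{proof}

\section{Constructing first integrals from unitary representations}\label{sec:unitary}

Fix a nonzero space $\cH=\cH^p(L)$. A Hilbert space of holomorphic forms is always assumed to have continuous point evaluations. It is then the same thing as a positive definite kernel $\cK(x,y)$, holomorphic in $x$ and antiholomorphic in $y$. It is called invariant if $\cK$ is invariant.

\begin{definition}
A \emph{transverse system} for $\cH$ consists of a nonzero $\Gamma$-invariant Hilbert space $\cV$ of closed holomorphic $j$-forms on $\tX$, and a $\Gamma$-invariant coherent subsheaf $\cN\subset\Omega^1_{\tX}$ of rank $j$, such that
\begin{enumerate}
\item $\cV$ has no nonzero finite-dimensional invariant subspace;
\item the local sections of $\cN$ kill both $\cV$ and $\cH$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:unitary}
Assume that $\Gamma$ has no infinite linear representation and that $\cH$ has a transverse system. Then $(X,\Gamma)$ has a first integral in degree $p$.
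\end{proposition}

\begin{proof}
Let $\mathcal F$ be the Fr\'echet space of closed holomorphic $j$-forms killed by $\cN$. The ratio $\varphi$ of two nonzero elements of $\mathcal F$ is a meromorphic function. Since both forms are closed, $d\varphi$ kills them. So $d\varphi$ lies in $\cN$ at general points, and kills $\cH$.

\smallskip\noindent\textbf{Step 1.} \emph{$\mathcal F$ contains an irreducible invariant Hilbert space of infinite dimension.}

Consider the invariant kernels of Hilbert subspaces of $\mathcal F$, normalized by $\int_X\tr\cK(x,x)\,dV=1$. By Montel's theorem they form a compact metrizable convex set. Its extreme points give irreducible representations. By Choquet's theorem, the kernel of $\cV$ is an integral of extreme kernels.

Suppose that all of these have finite dimension. Each then consists of forms fixed by a normal subgroup of finite index, and there are countably many such subgroups. So the kernel of $\cV$ dominates a nonzero invariant kernel whose forms are all fixed by one subgroup of finite index. Its space is a finite-dimensional invariant subspace of $\cV$, a contradiction.

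\smallskip
Now consider all subgroups of finite index in $\Gamma$, and all infinite-dimensional Hilbert spaces $\cV\subset\mathcal F$ which are invariant and irreducible under such a subgroup. Each gives a nonconstant meromorphic map $\Phi:\tX\dashrightarrow\bP(\cV^*)$, to the space of lines in $\cV^*$. Choose $\cV$ so that the generic rank $k$ of $\Phi$ is minimal. Passing to a finite \'etale cover, we may assume that the subgroup is $\Gamma$.

Let $\tX^0$ be the connected Zariski open set on which $\Phi$ is holomorphic of rank $k$. For $x\in\tX^0$, the image of the germ of $\tX$ at $x$ is a germ $Y_x$ of real analytic K\"ahler manifold. It lies in no closed hyperplane.

\smallskip\noindent\textbf{Step 2.} \emph{$Y_x$ has no nonzero holomorphic Killing field.}

Let $\mathfrak g_x$ be the finite-dimensional space of such fields. By Calabi's rigidity theorem \cite{Cal}, a local holomorphic isometry of $Y_x$ extends uniquely to a projective unitary transformation. So $\mathfrak g_x$ is identified with a set of one-parameter subgroups of $\mathrm{PU}(\cV^*)$. Germs of Killing fields on a real analytic manifold continue along paths \cite{Nom}. Hence this set and its linear structure are locally constant in $x$, and so independent of $x$.

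The group $\Gamma$ acts linearly on this space by conjugation. By hypothesis a subgroup $\Gamma_1$ of finite index acts trivially. Lift the flow of a nonzero field to a unitary group $U_t$. For $\gamma\in\Gamma_1$ we have $\gamma U_t\gamma^{-1}=e^{ic(\gamma)t}U_t$, where $c:\Gamma_1\to\R$ is a homomorphism. Again by hypothesis, $c=0$.

As a representation of $\Gamma_1$, the space $\cV$ is a finite sum of infinite-dimensional irreducible ones, so its commutant has finite dimension. The group $U_t$ therefore acts by scalars on some irreducible summand $\cV'$. The map associated with $\cV'$ is $\Phi$ followed by a linear projection, and this projection is constant along the flow on $Y_x$. Its generic rank is less than $k$, contrary to minimality.

\smallskip\noindent\textbf{Step 3.}
The foliation $\ker d\Phi$ and the form $\theta=\Phi^*\omega_{\rm FS}$ descend to $X$. The form $\theta$ extends smoothly to a modification of $X$ on which the base ideal of $\cV$ is invertible. Hence $\int\theta^k\wedge\omega^{n-k}<\infty$.

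Let $T'\Subset T$ be small transversal discs, with $T$ identified with a piece of some $Y_x$. Suppose that a leaf in $X$ contains infinitely many distinct points $t_1,t_2,\dots$ of $T'$. Holonomy gives germs of holomorphic isometries $h_m:(T,t_1)\to(T,t_m)$. An isometry is expressed in terms of its $1$-jet by the exponential maps. Since the metric is real analytic, the $h_m$ therefore extend to a fixed ball, and a subsequence converges. We obtain nontrivial isometries $h_m^{-1}h_{m'}$ tending to the identity. Divide their difference from the identity by the size of its $1$-jet. A subsequence converges to a nonzero holomorphic Killing field, contradicting Step 2.

So Lemma \ref{lem:leaves} gives a nonconstant rational function $\varphi$ constant on the leaves. At a general point, $d\varphi$ is a combination of differentials of ratios of elements of $\cV$. Hence it kills $\cH$.
\end{proof}

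\begin{proposition}\label{prop:amenable}
If $\Gamma$ is infinite and amenable and has no infinite linear representation, then $\cH$ has a transverse system.
\end{proposition}

\begin{proof}
Such a group does not have property (T). By \cite{Mok95,KS} there are an affine isometric action of $\Gamma$ on a Hilbert space and a nonconstant equivariant harmonic map $f$ from $\tX$ to that space. Since $X$ is K\"ahler, $f$ is pluriharmonic. Let $\cU$ be the closed span of the values of the holomorphic form $\eta=\partial f$ in the complexified Hilbert space. It is a unitary representation of $\Gamma$.

Let $\cU_0\subset\cU$ be a finite-dimensional invariant subspace. The projection of $f$ to $\cU_0$ is harmonic and equivariant for an affine action, which must have finite image. So the projection is constant, and $\cU_0=0$. Thus $\cU$ is weakly mixing, and no tensor power of $\cU$ has a nonzero finite-dimensional invariant subspace.

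Let $\cN$ be the sheaf generated by the scalar components of $\eta$, and let $j$ be its rank. It kills $\cH$ by Lemma \ref{lem:psh}. Take for $\cV$ the space of scalar components of the nonzero $\bigwedge^j\cU$-valued form $\eta\wedge\dots\wedge\eta$.
\end{proof}

\section{Constructing a transverse system on a non-amenable cover}\label{sec:core}

\begin{theorem}\label{thm:core}
Let $X$ be projective of dimension $n\geq2$, and let $\Gamma$ be non-amenable. Then every nonzero space $\cH=\cH^p(L)$ has a transverse system.
\end{theorem}

Here is the idea. We build equivariant partitions of unity from almost psh functions. Let $j$ be the least degree in which there are almost holomorphic forms localized on the scale of these partitions. By a Hardy inequality, the differentials of the partition almost kill both these forms and $\cH$. If the common annihilator had rank less than $j$, the Whitney $j$-forms of the partition would be negligible. We could then solve $\partial$ downwards from degree $j-1$ to degree $0$, and conclude that $X$ has volume zero.

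\subsection{Potentials and small subsets of $\Gamma$}
Fix a connected open set $D\Subset\tX$ with $\Gamma D=\tX$. Let $S=\{s\in\Gamma:sD\cap D\neq\emptyset\}$; this is a finite symmetric generating set. For $A\subset\Gamma$ put $AD=\bigcup_{\gamma\in A}\gamma D$.

Choose an ample Hermitian line bundle on $X$ whose pull-back is generated by its $L^2$ holomorphic sections; this is possible by H\"ormander's estimates. Let $\Theta$ be its curvature form. Let $B=\sum|s_l|^2$, where $(s_l)$ is an orthonormal basis of these sections. The function $B$ is smooth, positive and invariant. We take for $\omega$ a multiple of a Fubini--Study form, large enough that $\omega\geq\Theta+dd^c\log B$. In particular $\omega$ is real analytic.

Let $\cP$ be the set of smooth functions $\phi\leq0$ on $\tX$, bounded together with their derivatives, such that $dd^c\phi\geq-\omega$. For $a\geq b\geq1$ put
\[
E(a,b)=\Big\{\gamma\in\Gamma:\ \text{every $\phi\in\cP$ with $\sup_D\phi\leq-a$ satisfies $\sup_{\gamma D}\phi\leq-b$}\Big\}.
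\]
This set increases with $a$ and decreases with $b$.

\begin{lemma}\label{lem:E}
\begin{enumerate}
\item $E(a,b)E(b,c)\subset E(a,c)$, and $E(a,b)\subset E(ta,tb)$ for $t\geq1$.
\item There is $\lambda>0$ with $S\subset E(a,\lambda a)$ for all large $a$.
\item $|E(a,1)|\leq Ca^n$.
\item There is $\phi\in\cP$ with $\sup_D\phi\leq-a$ and $\sup_{\gamma D}\phi\geq-b-C\log(2a)$ for every $\gamma\notin E(a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) holds because $\cP$ is stable under $\Gamma$ and under multiplication by $1/t$. For a compact set $K$ and $x\in K$, the submean value inequality gives
\begin{equation}\label{harnack}
\int_K|\phi|\leq C_K(1+|\phi(x)|)\qquad(\phi\in\cP).
\end{equation}
This proves (ii).

For (iii), let $B_m$ be defined like $B$, using only the sections that vanish to order $m$ at a fixed point. Then $0\leq B_m\leq B$ and $\int(B-B_m)\leq m^n$. By the Schwarz lemma, $B_m\leq Ce^{-m}$ on a fixed small ball. The function
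\[
\phi^{(m)}=\log\big((1-e^{-m})B_m/B+e^{-m}\big)
\]
lies in $\cP$ and satisfies $\int(1-e^{\phi^{(m)}})\leq Cm^n$. By \eqref{harnack}, it is at most $-a$ on $D$ for some $m\leq Ca$. The integral bound shows that $\sup_{\gamma D}\phi^{(m)}\leq-1$ for at most $Ca^n$ elements $\gamma$. This proves (iii).

For each of these elements that lies outside $E(a,b)$, choose a function in $\cP$ which witnesses this fact. Let $\phi_1,\dots,\phi_N$ be these functions together with $\phi^{(m)}$. Then $\phi=\log(N^{-1}\sum e^{\phi_l})$ proves (iv).
\end{proof}

We now choose scales at which these sets are almost closed under products. For $0<\ep<1$ put
\[
E_M(\ep)=E(M^{1+\ep},M^{1-\ep}),\qquad e(\ep)=\limsup_{M\to\infty}\frac{\log|E_M(\ep)|}{\log M}.
\]
The function $e$ is nondecreasing, and it is bounded by Lemma \ref{lem:E}(iii). Let $e_0$ be its limit as $\ep\to0$. Choose $M_i\to\infty$ and $\ep_i\to0$ such that
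\[
E:=E_{M_i}(\ep_i)\quad\text{has cardinality}\quad R=M_i^{e_0+o(1)}.
\]
From now on everything depends on $i$, which we usually omit and always take large. Constants $C$ are independent of $i$. We write $x\lesssim y$ for $x\leq M^{o(1)}y$.

A sequence $A=(A_i)$ of subsets of $\Gamma$ is \emph{small} if $A_i\subset E_{M_i}(\ep_i')$ for some $\ep_i'\to0$.

\begin{lemma}\label{lem:small}
Finite unions and products of small sets are small, and $S^\ell$ is small if $\ell=o(\log M)$. If $A$ and $A'$ are small, then $|A|\lesssim R$ and $|AA'^{-1}|\lesssim R$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:E}(i) gives $E_M(\ep)E_M(\ep')\subset E_M(2\ep+\ep')$. Together with (ii), it gives $S^\ell\subset E(M,\lambda^\ell M)$. The bound on $|A|$ follows from the definition of $e_0$.

For the last bound we use Ruzsa's triangle inequality. Write each $x\in AA'^{-1}$ in a fixed way as $aa'^{-1}$. The map $(x,\gamma)\mapsto(a\gamma,a'\gamma)$ embeds $AA'^{-1}\times E$ in $AE\times A'E$. Hence $|AA'^{-1}|\,R\lesssim R^2$.
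\end{proof}

\subsection{Cut-off functions and a Hardy inequality}
Fix a smooth function $h:[0,1]\to[0,1]$ with $h=1$ on $[0,\frac12]$ and $h=0$ on $[\frac34,1]$.

\begin{lemma}\label{lem:cut}
For each small $A$ there are a small $A'$, a number $\tau\lesssim M^{-1}$, and smooth functions $v,\zeta:\tX\to[0,1]$ with the following properties. Put $\kappa=h(v)\zeta$.
\begin{enumerate}
\item $v$ has bounded derivatives, $v=0$ on $AD$, and $dd^cv\geq-\tau\omega$.
\item $\zeta=1$ on $AD$, $\supp\zeta\subset A'D$, and $|d\zeta|\leq C$.
\item For every fixed $N$ and every $(q,0)$-form $\beta\in W^{1,2}$, with values in any unitary flat line bundle,
\[
\|h(v)\,\partial\zeta\wedge\beta\|\leq M^{-N}(\|\beta\|+\|\db\beta\|).
\]
\item For the same forms, $\|\partial\kappa\wedge\beta\|^2\lesssim\|\db\beta\|^2+M^{-1}\|\beta\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A\subset E(a,b)$ with $a,b=M^{1+o(1)}$, and put $b'=b/(\log M)^2$. Let $\phi$ be given by Lemma \ref{lem:E}(iv) for $(a,b')$. Put $v=F(\phi/b)$, where $F$ is a fixed smooth convex function with $F=0$ on $(-\infty,-1]$, $F(0)=1$ and $0\leq F'\leq2$. This gives (i).

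Let $\zeta_0$ be a smooth nonnegative function with compact support in $D$ whose translates sum to $1$. Put $A_1=E(a,b')$ and $A'=A_1S$, and let $\zeta=\sum_{\gamma\in A'}\zeta_0\circ\gamma^{-1}$. Then $\zeta=1$ on $A_1D$, and (ii) holds.

The support of $d\zeta$ is covered by the sets $\gamma D$ with $\gamma\in A'\setminus A_1$. On each of them $\sup\phi\geq-2b'$. Thus $\phi/b'$ ranges in an $L^1$-bounded family of quasi-psh functions near $\gamma\overline D$. Skoda's uniform integrability theorem \cite[Chapter 2]{GZ} gives $\int_{\gamma D}e^{-c\phi/b'}\leq C$ for some fixed $c>0$. Where $h(v)\neq0$ we have $\phi<-b/8$. So $h(v)\,d\zeta$ vanishes outside a set of volume at most $C|A'|e^{-c(\log M)^2/8}$. Now (iii) follows from H\"older's inequality and the estimate $\|\beta\|_{L^{2n/(n-1)}}\leq C(\|\beta\|+\|\db\beta\|)$.

For (iv) we argue as Donnelly and Fefferman \cite{DF}. Apply \eqref{BK} with $\psi=v^2/8$ and $w=e^{-\psi}\beta$:
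\[
\|\partial\beta-\partial\psi\wedge\beta\|^2_{-\psi}+\|\partial^*\beta\|^2_{-\psi}\geq\tfrac14\|\partial v\wedge\beta\|^2_{-\psi}-C\tau\|\beta\|^2 .
\]
We have $|\partial\psi\wedge\beta|\leq\frac14|\partial v\wedge\beta|$ and $\|\partial\beta\|^2+\|\partial^*\beta\|^2=\|\db\beta\|^2$. Hence $\|\partial v\wedge\beta\|^2\leq C(\|\db\beta\|^2+\tau\|\beta\|^2)$. Combine this with (iii).
\end{proof}

Apply the lemma to $A=E$, write $E'$ for $A'$, and put $\kappa_\gamma=\kappa\circ\gamma^{-1}$. Define the invariant objects
\[
\Sigma=\sum_\gamma\kappa_\gamma,\qquad g=\frac1R\sum_\gamma i\,\partial\kappa_\gamma\wedge\db\kappa_\gamma .
\]
At each point at least $R$ of the $\kappa_\gamma$ equal $1$, so $\Sigma\geq R$. The number of supports containing a given point is $\lesssim R$.

If $A$ is small and $\supp\kappa_\gamma$ meets $AD$, then $\gamma\in ASE'^{-1}$. So Lemmas \ref{lem:small} and \ref{lem:cut}(iv) give the basic estimate
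\begin{equation}\label{hardy}
\int_{AD}g\wedge S_\beta\lesssim\|\db\beta\|^2+M^{-1}\|\beta\|^2 .
\end{equation}

Each $\partial\kappa_\gamma$ is a bounded multiple of $\partial v_\gamma$, where $v_\gamma=v\circ\gamma^{-1}$, plus a bounded form. Moreover $i\partial v\wedge\db v\leq\frac12dd^cv^2+\omega$. The Chern--Levine--Nirenberg inequality \cite[Chapter III]{Dem} therefore gives
\begin{equation}\label{CLN}
\int_D|\partial\kappa_{\gamma_1}\wedge\dots\wedge\partial\kappa_{\gamma_q}|^2\leq C
\end{equation}
uniformly in the $\gamma_l$. Let $\sigma_q(g)$ be the $q$-th elementary symmetric function of the eigenvalues of $g$. By Cauchy--Binet and \eqref{CLN},
\begin{equation}\label{sigma}
\sigma_q(g)=\frac1{q!\,R^q}\sum_{\gamma_1,\dots,\gamma_q}|\partial\kappa_{\gamma_1}\wedge\dots\wedge\partial\kappa_{\gamma_q}|^2,\qquad\int_D\sigma_q(g)\lesssim1 .
\end{equation}

\subsection{Solving $\partial$ with small support}
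For $0\leq q\leq n$, the following condition says that there are no localized almost holomorphic $q$-forms.

\begin{enumerate}[label=$(N_q)$,leftmargin=3em]
\item For every $\ep>0$ there is $c>0$ such that, for all large $i$, every scalar $(q,0)$-form $\beta$ with $\|\beta\|\leq M^c$ and $\|\db\beta\|\leq M^{-\ep}$ satisfies $\|\beta\|_{L^2(E_M(c)D)}\leq M^{-c}$.
\end{enumerate}
The condition remains true when $c$ is decreased. For a tuple $\sigma=(\gamma_0,\dots,\gamma_q)$, put $D(\sigma,A)=\bigcap_l\gamma_lAD$.

\begin{lemma}\label{lem:solve}
Assume $(N_q)$. Let $0<\ep<\frac14$, and let $A$ be small. There is a small $A'$ with the following property for all large $i$. For every $\sigma\in\Gamma^{q+1}$ and every smooth $(q,0)$-form $u$ supported in $D(\sigma,A)$, there is a smooth $(q-1,0)$-form $w$ supported in $D(\sigma,A')$ such that
\[
\|w\|\leq2M^\ep\|u\|,\qquad\|u-\partial w\|\leq M^{-1}\|u\|+M^\ep\|\partial u\| .
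\]
For $q=0$ this is to be read with $w=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We find $c'>0$, depending only on $\ep$, such that if $\|u\|=1$ and $\|\partial u\|\leq M^{-\ep}$, then there is $w_1$ with small support in the above sense and
\begin{equation}\label{onestep}
\|w_1\|\leq M^\ep,\qquad\|u-\partial w_1\|\leq M^{-c'} .
\end{equation}

Let $c\leq\ep/2$ be given by $(N_q)$ for $\ep/2$. Let $v,\zeta,\kappa$ be given by Lemma \ref{lem:cut} for $A$, and let $v_l,\zeta_l,\kappa_l$ be their translates by $\gamma_l$. Put
\[
\Lambda=\frac{c\log M}{n+1},\qquad\psi=\Lambda\sum_lv_l^2,\qquad t=M^{-\ep}.
\]
Then $1\leq e^\psi\leq M^c$, the weight $\psi$ vanishes on $\supp u$, and
\[
dd^c\psi\geq2\Lambda\sum_li\partial v_l\wedge\db v_l-C\Lambda\tau\omega .
\]
Let $\Delta_\psi=\partial\partial_\psi^*+\partial_\psi^*\partial$, and define the smooth forms
\[
w=(t^2+\Delta_\psi)^{-1}\partial_\psi^*u,\qquad r=u-\partial w .
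\]
They satisfy $\partial_\psi^*w=0$, $\partial_\psi^*r=t^2w$ and $\partial r=\partial u$. Consequently
\[
\|r\|_\psi^2+2t^2\|w\|_\psi^2+\|\partial w\|_\psi^2=1,\qquad\|r\|_\psi^2\leq\langle r,u\rangle_\psi .
\]

Identity \eqref{BK} for $r$ gives
\[
\|\db(e^\psi r)\|^2_{-\psi}\leq\|\partial u\|^2+t^2+C\Lambda\tau\leq3M^{-2\ep}.
\]
So $\beta=e^\psi r$ satisfies $\|\beta\|\leq M^c$ and $\|\db\beta\|\leq M^{-\ep/2}$. For large $i$ we have $\supp u\subset\gamma_0E_M(c)D$. Applying $(N_q)$ to $\gamma_0^*\beta$, we obtain
\[
\|r\|^2\leq\|r\|^2_\psi\leq\langle\beta,u\rangle\leq M^{-c}.
\]
Identity \eqref{BK} for $w$ gives
\begin{equation}\label{west}
\|\db(e^\psi w)\|_{-\psi}^2+2\Lambda\sum_l\|\partial v_l\wedge w\|_\psi^2\leq1+C\Lambda\tau t^{-2}\leq2 .
\end{equation}

Put $\kappa_\sigma=\prod_l\kappa_l$ and $w_1=\kappa_\sigma w$. Then $\|w_1\|\leq t^{-1}$. Since $\kappa_\sigma=1$ on $\supp u$,
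\[
u-\partial w_1=\kappa_\sigma r-\partial\kappa_\sigma\wedge w .
\]
Where $h'(v_l)\neq0$ we have $\psi\geq\Lambda/4$. So \eqref{west} gives $\|h'(v_l)\partial v_l\wedge w\|\leq Ce^{-\Lambda/8}$. Lemma \ref{lem:cut}(iii), applied to $e^\psi w$, gives $\|h(v_l)\partial\zeta_l\wedge w\|\leq M^{-1}$. This proves \eqref{onestep} with $c'=c/(9n+9)$.

\smallskip\noindent\textbf{Step 2.} Apply Step 1 repeatedly to the remainder, at most $\lceil1/c'\rceil$ times. Each application replaces $A$ by a larger small set, and $\partial$ of the remainder stays equal to $\partial u$. If Step 1 ceases to apply, the remainder has norm at most $M^\ep\|\partial u\|$. Otherwise it ends with norm at most $M^{-1}\|u\|$. The norms of the successive primitives are bounded by a geometric series with sum at most $2M^\ep\|u\|$.
\end{proof}

\subsection{Whitney forms}
Fix an even Schwartz function $f_0$ with $f_0(0)=1$ whose Fourier transform has compact support. Put $P=f_0(\sqrt\Delta)$, where $\Delta$ is the Hodge Laplacian of $\tX$. This operator commutes with $\Gamma$, $\partial$ and $\db$. By finite propagation speed \cite{CGT}, it has a bounded smooth kernel supported within a fixed distance of the diagonal. It preserves integrals of compactly supported functions.

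\begin{proposition}\label{prop:whitney}
Let $1\leq j\leq n+1$, and assume $(N_q)$ for all $q<j$. Then there is no $c_0>0$ such that $\int_D\sigma_j(g)^{1/2}\leq M^{-c_0}$ for infinitely many $i$. In particular $(N_q)$ fails for some $q\leq n$, since $\sigma_{n+1}(g)=0$.
\end{proposition}

\begin{proof}
Suppose that $c_0$ exists, and pass to the corresponding subsequence.

\smallskip\noindent\textbf{Step 1: chains.}
A \emph{$q$-chain} is an alternating $\Gamma$-equivariant map $U$ from $\Gamma^{q+1}$ to smooth forms on $\tX$, such that $U(\sigma)$ is supported in $D(\sigma,A)$ for some small $A$ independent of $\sigma$. If $\gamma_0=1$ and $U(\sigma)\neq0$, then all $\gamma_l$ lie in $ASA^{-1}$. So the number of such tuples is $\lesssim R^q$. Put
\[
\nn U=\sqrt R\sum_{\sigma:\ \gamma_0=1}\|U(\sigma)\|,\qquad(\delta U)(\sigma)=\sum_{\gamma\in\Gamma}U(\gamma,\sigma).
\]
The sum defining $\nn U$ is a sum over $\Gamma$-orbits of tuples, so it does not matter which entry is set equal to $1$. It follows that $\nn{\delta U}\leq\nn U$. Also $\delta^2=0$, and $\delta$ commutes with $\partial$.

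If $H$ is a $1$-chain of functions, then
\begin{equation}\label{unimod}
\int_{\tX}(\delta H)(1)\,dV=0 .
\end{equation}
Indeed, the left side is the sum of $\int H(\sigma)$ over all orbits of pairs, and exchanging the two entries changes its sign.

\smallskip\noindent\textbf{Step 2: the Whitney chains.}
The functions $\rho_\gamma=\kappa_\gamma/\Sigma$ form a partition of unity. Its Whitney forms \cite{Whi} are
\[
W_q(\gamma_0,\dots,\gamma_q)=q!\sum_l(-1)^l\rho_{\gamma_l}\,\partial\rho_{\gamma_0}\wedge\dots\wedge\widehat{\partial\rho_{\gamma_l}}\wedge\dots\wedge\partial\rho_{\gamma_q}.
\]
From $\sum\rho_\gamma=1$ we get $\partial W_q=\delta W_{q+1}$. By homogeneity, $W_q$ equals $\Sigma^{-q-1}$ times the same expression in the $\kappa_\gamma$. Since $\Sigma\geq R$, estimate \eqref{CLN} gives
\begin{equation}\label{Wlocal}
\|W_q(\sigma)\|_{L^2(\gamma D)}\leq CR^{-q-1}\qquad\text{for all }\gamma\in\Gamma.
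\end{equation}
Hence $\|W_q(\sigma)\|\lesssim R^{-q-1/2}$ and $\nn{W_q}\lesssim1$. The smoothed chains $U_q=PW_q$ satisfy
\begin{equation}\label{Uq}
\partial U_q=\delta U_{q+1},\qquad\nn{U_q}\lesssim1,\qquad\int_{\tX}U_0(1)\,dV=\vol(X).
\end{equation}

By Cauchy--Schwarz and \eqref{sigma}, we have $\sum_\sigma|W_j(\sigma)|\lesssim\sigma_j(g)^{1/2}$ pointwise. Integration over $X$ gives
\[
\sum_{\sigma:\ \gamma_0=1}\|W_j(\sigma)\|_{L^1}\lesssim M^{-c_0}.
\]
By \eqref{Wlocal},
\[
\|U_j(\sigma)\|^2\leq\|U_j(\sigma)\|_{L^\infty}\|U_j(\sigma)\|_{L^1}\leq CR^{-j-1}\|W_j(\sigma)\|_{L^1}.
\]
Cauchy--Schwarz over the $\lesssim R^j$ relevant tuples yields $\nn{U_j}\lesssim M^{-c_0/2}$. Therefore $\nn{\partial U_{j-1}}\leq M^{-c_1}$, where $c_1=\min(c_0/3,1/2)$.

\smallskip\noindent\textbf{Step 3: descent.}
Put $\ep=c_1/(8n+8)$ and $U'_{j-1}=U_{j-1}$. For $q=j-1,\dots,0$ we construct $q$-chains of $(q,0)$-forms $U_q'=U_q-\delta H_{q+1}$, with $H_j=0$, such that
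\begin{equation}\label{induct}
\nn{U_q'}\leq M^{2(j-q)\ep},\qquad\nn{\partial U_q'}\leq M^{-c_1+2(j-1-q)\ep}.
\end{equation}
Given $U_q'$, apply Lemma \ref{lem:solve} to $U_q'(\sigma)$ for each $\sigma$ with $\gamma_0=1$. Extend the solutions equivariantly, and antisymmetrize. Antisymmetrization does not increase $\nn\cdot$. We obtain a $q$-chain $H_q$ of $(q-1,0)$-forms with
\begin{equation}\label{Hq}
\nn{H_q}\leq2M^\ep\nn{U_q'},\qquad\nn{U_q'-\partial H_q}\leq M^{-c_1+2(j-q)\ep}.
\end{equation}
For $q\geq1$ put $U_{q-1}'=U_{q-1}-\delta H_q$. By \eqref{Uq} and $\delta^2=0$, we have $\partial U'_{q-1}=\delta(U_q'-\partial H_q)$. So \eqref{induct} holds for $q-1$.

For $q=0$ we have $H_0=0$, and \eqref{Hq} says that $\nn{U_0'}\leq M^{-c_1/2}$. The support of $U_0'(1)$ has volume $\lesssim R$. By \eqref{unimod} and \eqref{Uq},
\[
\vol(X)=\int_{\tX}U_0'(1)\,dV\lesssim\nn{U_0'}\leq M^{-c_1/2}.
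\]
This is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{thm:core}}
Let $j\leq n$ be the least degree for which $(N_j)$ fails. After passing to a subsequence, there are $0<\ep<\frac12$, a small set $A$ and $(j,0)$-forms $\beta$ with
\[
\|\beta\|\lesssim1,\qquad1\lesssim\|\beta\|_{L^2(AD)},\qquad\|\db\beta\|\leq M^{-\ep}.
\]
Since $\|\beta-P\beta\|\leq C\|\db\beta\|$, we may replace $\beta$ by $P\beta$. Every Sobolev norm of $\db\beta$ is then $O(M^{-\ep})$.

\smallskip\noindent\textbf{Step 1: the Hilbert space.}
Put $m(r)=\sum_{\gamma\in AS^r}\|\beta\|^2_{L^2(\gamma D)}$. This is nondecreasing in $r$, and $\log(m(\infty)/m(0))=o(\log M)$. By the pigeonhole principle there are $r$ and $\ell\to\infty$ with
\[
r+2\ell=o(\log M),\qquad m(r+2\ell)=(1+o(1))\,m(r).
\]
The set $A^*=AS^{r+\ell}$ is small. For $s\in S^\ell$ we have $AS^r\subset A^*s\subset AS^{r+2\ell}$. Define
\[
\cK_i(x,y)=\frac1{m(r)}\sum_{\gamma\in A^*}(\gamma^*\beta)(x)\otimes\overline{(\gamma^*\beta)(y)} .
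\]
For each fixed $s$, the integral of $\tr\cK_i(x,x)$ over $sD$ tends to $1$, and $s^*\cK_i-\cK_i$ tends to $0$ in $L^2(D\times D)$. By elliptic estimates, a subsequence converges in $C^\infty_{\rm loc}$ to a nonzero positive definite kernel $\cK$, holomorphic in $x$ and antiholomorphic in $y$. It is invariant on $D\times D$, hence everywhere.

Let $\cV$ be the Hilbert space of $\cK$. Its forms are closed, because $\|\partial\beta\|\leq\|\db\beta\|$. Take a finite linear combination of point evaluations, and let $F(\gamma)$ be its value on $\gamma^*\beta$. The corresponding matrix coefficient of $\cV$ is the pointwise limit of the matrix coefficients of the vectors $m(r)^{-1/2}1_{A^*}F\in\ell^2(\Gamma)$, up to complex conjugation. Thus $\cV$ is weakly contained in the regular representation. Since $\Gamma$ is not amenable, $\cV$ has no nonzero finite-dimensional invariant subspace. In particular $j\geq1$, as closed $0$-forms are constant.

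Let $\cN\subset\Omega^1_{\tX}$ be the coherent sheaf of $1$-forms killing both $\cV$ and $\cH$. It is invariant, and its rank is at most $j$. It remains to prove that the rank equals $j$.

\smallskip\noindent\textbf{Step 2: the rank.}
Suppose that the rank is less than $j$. For $\alpha_1,\dots,\alpha_N\in\cH$, define Hermitian forms on the cotangent bundle by
\[
Q_i(\xi)=\frac1{m(r)}\sum_{\gamma\in A^*}|\xi\wedge\gamma^*\beta|^2+\sum_l|\xi\wedge\alpha_l|^2 .
\]
They converge in $C^\infty_{\rm loc}$ to a real analytic form $Q$. We can choose the $\alpha_l$, independently of $i$, so that $Q$ has rank at least $n-j+1$ at some point. Then $f_i=\sigma_{n-j+1}(Q_i)$ converges in $C^\infty_{\rm loc}$ to a real analytic function $f\not\equiv0$.

Near each point of $\overline D$, some directional derivative of $f$, of some order, is bounded away from zero. The same then holds for $f_i$, uniformly in large $i$. The one-variable sublevel set estimate gives $\nu>0$ with
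\begin{equation}\label{sublevel}
\vol\{x\in D:f_i(x)\leq t\}\leq Ct^\nu\qquad(t>0).
\end{equation}

Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $g$, and let $\xi_1,\dots,\xi_n$ be a corresponding orthonormal coframe. The span of $\xi_1,\dots,\xi_j$ meets the span of the $n-j+1$ top eigenvectors of $Q_i$. Since $Q_i$ is bounded, this gives
\[
\lambda_jf_i\leq C\sum_l\lambda_lQ_i(\xi_l).
\]
Apply \eqref{hardy} to $\beta$ on $A^*D$, and to each $\alpha_l$ on $D$. As $g$ is invariant, we obtain
\[
\int_D\lambda_jf_i\lesssim M^{-2\ep}.
\]
Together with \eqref{sublevel} for $t=M^{-\ep/2}$, this shows that $\lambda_j\leq M^{-\ep}$ on $D$ outside a set of volume $M^{-c_2}$, for some $c_2>0$. Now $\sigma_j(g)\leq C\lambda_j\sigma_{j-1}(g)$. By \eqref{sigma} and Cauchy--Schwarz,
\[
\int_D\sigma_j(g)^{1/2}\lesssim M^{-\ep/2}+M^{-c_2/2}.
\]
Since $(N_q)$ holds for all $q<j$, this contradicts Proposition \ref{prop:whitney}. So $\cN$ has rank $j$, and $(\cV,\cN)$ is a transverse system for $\cH$. \qed

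\section{$L^2$-vanishing and generically large fundamental groups}

\subsection{Proof of Theorem \ref{thmB}}
Among all counterexamples $(X,\Gamma,L,p)$, take one with $p$ minimal. Since $\sd(X,\Gamma)>p\geq0$, the group $\Gamma$ is infinite. Hence $p\geq1$ and $n\geq2$. By minimality, $\cH^{p-1}(L')=0$ for all generically finite surjective $X'\to X$ and all $L'$.

If $\Gamma$ has an infinite linear representation, Proposition \ref{prop:linear} gives a first integral in degree $p$. If it has none, then $\cH^p(L)$ has a transverse system, by Proposition \ref{prop:amenable} when $\Gamma$ is amenable and by Theorem \ref{thm:core} when it is not. Proposition \ref{prop:unitary} then gives a first integral. In either case, Lemma \ref{lem:descent} produces a counterexample in degree $p-1$. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{thmA}}
The passage to K\"ahler manifolds rests on an observation of Gromov, Campana and Koll\'ar \cite{Gro91,Cam95,Kol95}. We recall its proof.

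\begin{lemma}\label{lem:big}
Let $X$ be a compact K\"ahler $n$-fold, and let $\Gamma$ be generically large. If $H^{p,0}_{(2)}(\tX)\neq0$ for some $p$, then $X$ is projective. If this holds for $p=n$, then $K_X$ is big.
\end{lemma}

\begin{proof}
Let $r$ be the generic rank of the subsheaf of $\Omega^p_{\tX}$ generated by the $L^2$ holomorphic $p$-forms. By \eqref{mean}, the exterior products of $r$ such forms are $L^2$ sections of $\bigwedge^r\Omega^p_{\tX}$. They span an invariant Hilbert space $\cV$ and generate an invariant sheaf of rank one. On a smooth modification $X_1\to X$, the space $\cV$ generates the lift of a line bundle $F$, which maps nontrivially to the pull-back of $\bigwedge^r\Omega_X^p$.

We obtain an equivariant holomorphic map $\Phi:\tX_1\to\bP(\cV^*)$, and a smooth semipositive metric on $F$ with curvature $\Phi^*\omega_{\rm FS}$. The translates of any $s\in\cV$ tend weakly to zero, so the pointwise norm $|s|$ in this metric tends to zero at infinity. But $|s|$ is constant on the fibres of $\Phi$. Hence these fibres are compact.

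By generic largeness, $\Phi$ is an immersion at some point. So $F$ is big by Siu's theorem \cite{Siu}. Thus $X$ is Moishezon and K\"ahler, hence projective. For $p=n$ we have $r=1$, and $F$ is a subsheaf of the pull-back of $K_X$.
\end{proof}

If $H^{p,0}_{(2)}(\tX)\neq0$ for some $p<n$, then $X$ is projective by Lemma \ref{lem:big}, and this contradicts Theorem \ref{thmB}. Multiplication by $\omega^q$ identifies $L^2$ harmonic $(n-q,0)$-forms with $L^2$ harmonic $(n,q)$-forms \cite[1.2.A]{Gro91}. This proves (i). Atiyah's $L^2$-index theorem \cite{Ati} now gives
\[
\chi(X,K_X)=\sum_{q=0}^n(-1)^q\dim_\Gamma H^{n,q}_{(2)}(\tX)=\dim_\Gamma H^{n,0}_{(2)}(\tX)\geq0,
\]
which is (ii). Finally, (iii) follows from (ii) and Lemma \ref{lem:big}. \qed

\end{document}
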